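\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[Rational points on intersections of two quadrics]{Lower Bounds for Rational Points on Intersections of Two Quadrics}
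\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth quartic del Pezzo surface over $\Q$ with a rational point has $\gg_\epsilon B^{1-\epsilon}$ rational points of height at most $B$ in each adelic neighbourhood of that point. The exponent is the one predicted by Batyrev and Manin, and surfaces of Picard rank one are included. We also obtain the predicted exponent from below for smooth intersections of two quadrics in $\PP^5$ and for moduli spaces of twisted vector bundles on curves.
\end{abstract}

\maketitle

\section{Introduction}
\label{s1}
Let $X\subset\PP^4$ be a smooth intersection of two quadrics over $\Q$, that is, a del Pezzo surface of degree four. Suppose that $X(\Q)\neq\emptyset$, and let $H$ be the usual height on projective space. For an open set $U\subset X(\mathbb{A}_\Q)$ define
$$
N(U,B):=\#\{x\in X(\Q)\cap U: H(x)\leq B\}.
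$$
Batyrev and Manin~\cite{BM} predict that there are $B^{1+o(1)}$ points of height at most $B$ off the lines of $X$. Our aim is to establish the lower bound in this prediction for every $X$.

We first recall what is known. Much of the progress has come from counting points on conics uniformly in the coefficients, as in Sofos~\cite{Sof}, and summing over the fibres of a conic bundle. De la Bret\`eche and Browning~\cite{BB} proved Manin's conjecture for one quartic surface with a conic bundle. Browning and Sofos~\cite{BS} found the correct order of magnitude whenever $X$ has a conic bundle over $\Q$. Frei, Loughran and Sofos~\cite{FLS} gave the expected lower bound for any del Pezzo surface after a finite extension of the ground field. Over function fields, Tanimoto~\cite{Tan} treats a quartic surface of Picard rank two without a conic bundle.

None of these results applies to a general $X$, which has Picard rank one. On such a surface every curve defined over $\Q$ has degree divisible by $4$, so a rational curve carries only $O(B^{1/2})$ points. We know of no earlier lower bound with the predicted exponent for any of these surfaces.

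\begin{mainthm}
\label{t1}
Let $X\subset\PP^4$ be a smooth intersection of two quadrics over $\Q$, and let $U\subset X(\mathbb{A}_\Q)$ be an open set containing a rational point. Then for every $\epsilon>0$ and all large $B$ one has
$$
N(U,B)\gg_{X,U,\epsilon}B^{1-\epsilon}.
$$
\end{mainthm}

The method also works for pairs of quadratic forms in six variables, where the predicted exponent is $2$. For comparison, the asymptotic formula of Li, Rydin Myerson and Vishe~\cite{LMV} requires ten variables, or nine under the generalised Lindel\"of hypothesis.

\begin{thm}
\label{t2}
Let $X\subset\PP^5$ be a smooth intersection of two quadrics over $\Q$, and let $U\subset X(\mathbb{A}_\Q)$ be an open set containing a rational point. Then $N(U,B)\gg_{X,U,\epsilon}B^{2-\epsilon}$ for every $\epsilon>0$ and all large $B$.
\end{thm}

In both theorems $X$ satisfies weak approximation away from finitely many places, by \cite{SS} and \cite{CTS}. Hence, by \cite[Theorem 3.5.3]{Ser}, one can choose $U$ disjoint from any given thin set. The lower bounds therefore persist after the removal of the lines, or of any thin set.

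Theorem~\ref{t2} is a case of a more general statement. Let $C$ be a smooth projective geometrically connected curve over $\Q$ of genus $g\geq2$. Let $\cA$ be an Azumaya algebra of degree $r\geq 2$ on $C$ that becomes $\End(E_0)$ over $\Qb$, where $E_0$ is stable of degree prime to $r$. Let $M(\cA)$ be the moduli space of stable left $\cA$-modules of rank $r^2$ with trivial reduced determinant (see \cite{HS,Lie}). Over $\Qb$ these are the modules $E_0\otimes G$ with $G$ stable of rank $r$ and $\det G\cong\det E_0^*$. So $M(\cA)$ is a form of the usual moduli space of stable bundles with fixed determinant. It is a smooth Fano variety of Picard rank one, and it has the rational point $[\cA]$.

\begin{thm}
\label{t3}
Let $U$ be an adelic neighbourhood of $[\cA]$ in $M(\cA)$. For every $\epsilon>0$ and all large $B$, the set $U$ contains $\gg_{\cA,U,\epsilon}B^{1-\epsilon}$ rational points of anticanonical height at most $B$.
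\end{thm}

All three results are unconditional. They are lower bounds only: we do not obtain an asymptotic formula or remove the $\epsilon$. The implied constants are ineffective, because we use the Brauer--Siegel theorem.

The proof has two stages. Blowing up a rational point of the surface gives a conic bundle, and a closed point of odd degree $m$ on this bundle determines a rational point by linear algebra. Such a closed point consists of a binary form $f$ of degree $m$ and a point on a conic over the field defined by $f$. In \S\ref{s2}--\S\ref{s3} we count points on these conics from below, uniformly as the field varies. In \S\ref{s4}--\S\ref{s5} we deduce that forms of size $D$ yield $D^{2m-O(1)}$ distinct rational points of height $D^{2m+O(1)}$. The terms $O(1)$ do not depend on $m$, so Theorem~\ref{t1} follows on taking $m$ large. The other two theorems are proved in \S\ref{s6}.

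The reduction from odd degree to degree one is in the spirit of Springer~\cite{Spr}, and closed points of large degree on conic bundles were used by Salberger~\cite{Sal} to study zero-cycles. The main analytic step, Lemma~\ref{drift}, is an arithmetic counterpart of Raynaud's theorem~\cite{Ray} on general twists of semistable bundles of rank two. Its proof adapts the drift functions of Eskin, Margulis and Mozes~\cite{EMM,EM} to a walk on an id\`ele class group.

{\bf Notation.} The parameter $D$ tends to infinity, and implied constants may depend on all the other fixed data, including $m$. The constants $c_0$ and $\kappa$ do not depend on $m$, whereas an exponent written $O_m(1)$ may. For a finite set $S$ of places containing $\infty$, we write $\Z_S$ for the ring of $S$-integers. Reduced traces and norms are denoted by $\Trd$ and $\Nrd$, and the successive minima of a lattice of rank $n$ by $\lambda_1\leq\dots\leq\lambda_n$.

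\section{Preliminary estimates}
\label{s2}
In \S\ref{s2}--\S\ref{s3}, $C$ is either $\PP^1$ or a smooth projective geometrically connected curve over $\Q$ of genus $g\geq2$. We let $\cA$ be a sheaf of algebras on $C$ that is locally free of rank $r^2\geq4$ and Azumaya outside a finite set. We fix the following data.

The first datum is a line bundle $L$ of large degree $m$. The second is a \emph{base pair} $(f_0,y_0)$. Here $f_0\in H^0(L)$ has a reduced divisor $Z_0=\operatorname{Spec}K_0$ with $\cA|_{Z_0}\cong\End(K_0^r)$, and $y_0\in K_0^r$ is an integral vector that vanishes at no point of $Z_0$. If $C=\PP^1$ we require $\infty\notin Z_0$. The third is a line bundle $N_1$, together with finitely many forms $F_i$ of positive degree in the maximal minors of the linear map
$$
\mu_y:H^0(\cA\otimes N_1)\longrightarrow\cF\otimes N_1,\qquad\psi\mapsto\psi y.
$$
Here $y$ lies in one of the modules $\cF$ of rank $rm$ introduced below, and $h^0(\cA\otimes N_1)\geq rm$.

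Let $S\ni\infty$ be a finite set of places such that all these data extend over $\Z_S$, with $C$ smooth. We include in $S$ every prime below a large bound depending on the data. For $v\in S$ and $f$ close to $f_0$ in $H^0(L)\otimes\Q_v$, we may identify the algebra of the divisor of $f$ with $K_0\otimes\Q_v$, and the restriction of $\cA$ with $\End((K_0\otimes\Q_v)^r)$, continuously in $f$. We trivialise line bundles along this divisor continuously as well. Fix small compact neighbourhoods $\Omega_v$ of $f_0$ and $\Omega_v'$ of $y_0$.

Let $f$ be a section of $L$ over $\Z_S$, with divisor $Z$. For $p\notin S$ let $O_p$ be the coordinate ring of $Z\otimes\Z_p$. We call $f$ \emph{admissible} if it has the following properties.
\begin{enumerate}[\upshape ({A}1)]
\item We have $f/D\in\Omega_\infty$, and $f\in\Omega_v$ for finite $v\in S$. The section $f$ is non-zero modulo every $p\notin S$, and $Z_\Q$ is the spectrum of a field $K$.
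\item For at least $(\log D)^2$ primes $p\in[P_0,2P_0]$, where $P_0=(\log D)^3$, the reduction of $f$ has a simple zero in $C(\F_p)$.
\item For each $p\notin S$ we are given a left $\cA$-module $\cF_p$, free of rank $r$ over $O_p$, with $\cA\otimes K\otimes\Q_p=\End(\cF_p\otimes\Q_p)$.
\item The common zeros $y$ of the $F_i$ have codimension at least two in characteristic zero. For no $p\notin S$ do they fill $\cF_p\otimes\overline{\F}_p$.
\end{enumerate}
If $\cA$ is Azumaya along $Z$ modulo $p$, then $\cF_p$ exists and is unique up to isomorphism, since $O_p$ is a product of complete local rings with finite residue fields. We call $y\in\cF_p$ \emph{good} if some $F_i$ is a unit at $y$. In that case $\mu_y$ is surjective, so $y$ generates $\cF_p$ over $\cA$. In particular $y$ is non-zero modulo each maximal ideal of $O_p$.

For admissible $f$, the algebra $\cA\otimes K$ splits at every place, so $\cA\otimes K\cong\End(K^r)$. Identify the completions of $K^r$ with the local modules above, compatibly with $\cA$ and, at almost all $p$, with a fixed lattice. For finite $p\in S$ let $O_p$ be the maximal order of $K_0\otimes\Q_p$, and put $\cF_p=O_p^r$. The rings $O_p$ are the completions of an order $O$ of $K$. Each id\`ele $a$ of $K$ now defines an $O$-module
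$$
\Lambda_a:=\{y\in K^r:a_py\in\cF_p\text{ for all }p\}.
$$
With the norm $|a_\infty y|$, this is a Euclidean lattice of rank $n:=rm$.

Let $\kappa>0$. A \emph{solution} for $f$ is a point $[y]\in\PP^{r-1}(K)$ for which there is an id\`ele $a$ such that $a_py$ is good for all $p\notin S$, $a_vy\in\Omega_v'$ for all $v\in S$, and
\begin{equation}
\label{sol}
\covol(\Lambda_a)=D^{-\kappa},\qquad\lambda_n(\Lambda_a)\leq D^{-1/m}.
\end{equation}
The annihilator of $y$ is a left ideal $I\subset\cA$ over $\Z_S$, with $\cA/I\cong\Lambda_a\otimes\Z_S$. It is a vector bundle, because $\cA/I$ is locally free on the divisor $Z$. Moreover $I$ determines $Z$ and $[y]$, and $Z$ determines $f$ up to $O(1)$ possibilities.

\begin{prop}
\label{prop}
There is a constant $\kappa$, depending only on $C$ and $\cA$, such that the following hold for every admissible $f$ once $D$ is large.
\begin{enumerate}[\upshape (i)]
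\item There are $\gg D^{m-2}$ solutions for $f$.
\item Let $I$ be the ideal of a solution. There are $O(D^{2r})$ elements $\chi\in\cA\otimes\Q(C)$ such that $I\chi\subset\cA$ over $\Z_S$ and such that $f\chi\in H^0(\cA\otimes L)$ has norm $O(D)$ at $\infty$ and $O(1)$ at the finite places of $S$.
\end{enumerate}
\end{prop}

We will use the following uniform geometric sieve of Browning and Heath-Brown~\cite[Lemma 2.1]{BHB}.

\begin{lem}
\label{sieve}
Let $R,T,z\geq2$. Let $G_1,\dots,G_s\in\Z[x_1,\dots,x_k]$ have bounded degrees, coefficients of modulus at most $T$, and no common factor in $\Z[x_1,\dots,x_k]$. The proportion of integer vectors $x\in[-R,R]^k$ for which the $G_i(x)$ have a common prime factor exceeding $z$ is
$$
\ll\frac{\log RT}{z\log z}+\frac{\log RT}{R}.
$$
The implied constant depends only on $k$ and the degrees.
\end{lem}

We always take
\begin{equation}
\label{W}
z:=\frac{\log D}{4m},\qquad W:=\prod_{p\leq z,\ p\notin S}p\leq D^{1/(2m)},
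\end{equation}
with $R\gg D^{1/(2m)}$ and $RT\leq D^{O_m(1)}$. The proportion in the lemma is then $o(1)$. The primes up to $z$ will be handled by fixing a residue class modulo $W$.

\begin{lem}
\label{roots}
Let $f=f_1+\sum x_ih_i$, where $x$ runs over the integer points of a box with sides at least $D^{1/2}$. Suppose that for each prime $p\in[P_0,2P_0]$, after $O(1)$ points of $C(\F_p)$ are discarded, the span of the $h_i$ modulo $p$ separates the remaining points and their tangent vectors. Then {\rm(A2)} holds for all but a proportion $o(1)$ of the $x$.
\end{lem}
\begin{proof}
There are $p+O(\sqrt p)$ remaining points. The section $f$ has a simple zero at a given one with density $p^{-1}-p^{-2}$, and vanishes at a given pair with density $p^{-2}$. By inclusion--exclusion, it has a simple zero in $C(\F_p)$ with density at least $\frac12+o(1)$. For two different primes these events are independent up to $O(P_0^2D^{-1/2})$. There are $\gg(\log D)^3/\log\log D$ primes in the range, so Chebyshev's inequality gives the result.
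\end{proof}

\section{Counting lattice points}
\label{s3}
In this section we prove Proposition~\ref{prop}. Fix an admissible $f$.

The discriminant of $f$ is a form of degree $2m+2g-2$ in $f$. The resultant of $f$ with a section of a line bundle $N$ is a form of degree $\deg N$ in $f$. Both are non-zero at $f_0$ when that section is general. Thus (A1) gives
\begin{equation}
\label{twist}
|\disc O|\asymp D^{2m+2g-2},\qquad\covol(\Lambda\otimes N)\asymp\covol(\Lambda)\,D^{-j\deg N}.
\end{equation}
Here $N$ is any fixed line bundle, and $\Lambda$ is a torsion-free $O$-module of rank $j$ with a Euclidean norm compatible with $K\otimes\mathbb{R}$. For very ample $N$, the second estimate follows on multiplying by a general section. Any other $N$ is a quotient of two very ample bundles.

For a $\Q$-subspace $V\subset K^r$ of dimension $k$, put
$$
\delta_a(V):=\frac kn\log\covol(\Lambda_a)-\log\covol(V\cap\Lambda_a).
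$$
Choose a line bundle $N_0$ of positive degree such that $\cA\otimes N_0$ is globally generated, and set $c_0:=r\deg N_0$.

\begin{lem}
\label{semi}
If $V$ is a $K$-subspace and $D$ is large, then $\delta_a(V)\leq c_0\log D$.
\end{lem}
\begin{proof}
Let $0<j<r$ be the dimension of $V$ over $K$. Put $\Lambda'=V\cap\Lambda_a$ and $\Lambda''=\Lambda_a/\Lambda'$. A $j\times(r-j)$ matrix of sections of $\cA\otimes N_0$ defines a $K$-linear map
$$
V^{r-j}\longrightarrow(K^r/V)^j\otimes N_0.
$$
The sections span $\End(K^r)\otimes N_0$ over $K$, so the determinant of this map is a non-zero polynomial in their coordinates, of degree $j(r-j)$. It is therefore non-zero for some choice of bounded integer coordinates.

The resulting map has bounded norm, and a fixed multiple of it sends $(\Lambda')^{r-j}$ into $(\Lambda'')^j\otimes N_0$. By \eqref{twist},
$$
\covol(\Lambda')^{r-j}\gg\covol(\Lambda'')^jD^{-j(r-j)\deg N_0}.
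$$
The lemma follows, since $\covol(\Lambda')\covol(\Lambda'')=\covol(\Lambda_a)$.
\end{proof}

Up to scaling, the isometry class of $\Lambda_a$ depends only on the image of $a$ in the compact group $\cG:=\mathbb{A}_K^\times/K^\times\mathbb{R}_{>0}$. We now show that many of these lattices are nearly well rounded.

\begin{lem}
\label{drift}
For a proportion $\gg1$ of $a\in\cG$, with respect to Haar measure, one has
$$
\lambda_n(\Lambda_a)\ll D^{2rc_0/m}\covol(\Lambda_a)^{1/n}.
$$
\end{lem}
\begin{proof}
Normalise $\Lambda_a$ to have covolume $1$. Put $c:=2c_0m^{-2}\log D$, and define
$$
\phi_a(V):=\delta_a(V)-ck(n-k),\qquad\Phi(a):=\max_V\phi_a(V),
$$
where $k=\dim_\Q V$. Then $\Phi$ is a continuous function on $\cG$. Suppose that $\Phi(a)>c$, and call $V$ \emph{critical} if $\phi_a(V)>\Phi(a)-c$.

A critical subspace has $\phi_a(V)>0$, so it is not $0$ or $K^r$. Nor is it any other $K$-subspace, since those have $k(n-k)\geq m^2$ and hence $\phi_a(V)<0$ by Lemma~\ref{semi}.

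For any $V$ and $V'$ we have the standard inequality
$$
\delta_a(V\cap V')+\delta_a(V+V')\geq\delta_a(V)+\delta_a(V').
$$
If neither subspace contains the other, then the concavity of $k(n-k)$ gives
$$
\phi_a(V\cap V')+\phi_a(V+V')\geq\phi_a(V)+\phi_a(V')+2c.
$$
This is impossible when both are critical. So the critical subspaces form a chain, and there are fewer than $n$ of them.

By (A2) there are at least $(\log D)^2$ primes $p\in[P_0,2P_0]$ lying below an invertible prime ideal $\fp$ of $O$ of norm $p$. Choose one such $\fp$ for each $p$, and an id\`ele $\pi_\fp$ with $\Lambda_{a\pi_\fp}=\fp\Lambda_a$. Let $j_\fp$ be the dimension of the image of $V\cap\Lambda_a$ in $\Lambda_a/\fp\Lambda_a\cong\F_p^r$. Then
\begin{equation}
\label{step}
\phi_{a\pi_\fp}(V)-\phi_a(V)=\Big(\frac km-j_\fp\Big)\log p.
\end{equation}
In particular $\Phi(a\pi_\fp)\leq\Phi(a)+r\log2P_0$ for every $a$.

Let $V$ be critical, and let $j=\dim_KKV$. Since $V\neq KV$, we have $k/m-j\leq-1/m$. We claim that $j_\fp=j$ for all but $O(\log D)$ of our primes.

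For a non-zero $y\in\Lambda_a$, the lattice $Oy$ has covolume $\ll|\disc O|^{1/2}|a_\infty y|^m$. By Lemma~\ref{semi} this covolume is at least $D^{-c_0}$. Hence $\lambda_1(\Lambda_a)\geq D^{-O_m(1)}$. As $\covol(V\cap\Lambda_a)\leq1$, the lattice $V\cap\Lambda_a$ has a basis of vectors of length $D^{O_m(1)}$. Some $j$ of these are independent over $K$. By Lemma~\ref{semi} again, they generate an $O$-submodule of index $D^{O_m(1)}$ in $KV\cap\Lambda_a$. If $p$ does not divide this index then $j_\fp=j$, which proves the claim.

A subspace that is not critical satisfies
$$
\phi_{a\pi_\fp}(V)\leq\Phi(a)-c+r\log2P_0\leq\Phi(a)-\log P_0
$$
when $D$ is large. Combining this with \eqref{step} and the claim, we find that if $\Phi(a)>c$ then
$$
\Phi(a\pi_\fp)\leq\Phi(a)-m^{-1}\log P_0
$$
for all but a proportion $O(1/\log D)$ of our primes.

Now average over $\fp$ and over $a\in\cG$. The mean of $\Phi(a\pi_\fp)-\Phi(a)$ is zero, by the invariance of Haar measure. If $\nu$ is the proportion of $a$ with $\Phi(a)\leq c$, it follows that
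$$
0\leq\nu r\log2P_0-(1-\nu)\big(m^{-1}+o(1)\big)\log P_0.
$$
Thus $\nu\gg1$. When $\Phi(a)\leq c$, every hyperplane $V$ has $\delta_a(V)\leq cn$. This says that the dual lattice has $\lambda_1\geq e^{-cn}$. Hence $\lambda_n(\Lambda_a)\ll e^{cn}=D^{2rc_0/m}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Take $\kappa:=r(2rc_0+2)$.

(i) Represent each class supplied by Lemma~\ref{drift} by an id\`ele $a$ with $\covol(\Lambda_a)=D^{-\kappa}$. Then $\lambda_n(\Lambda_a)\ll D^{-2/m}$, so \eqref{sol} holds. We show that $\Lambda_a$ contains a vector which gives a solution.

The conditions at the finite places of $S$ hold throughout a suitable coset of $q\Lambda_a$, where $q$ is a fixed product of primes in $S$. By (A4) and the choice of $S$, there is a good residue class modulo each prime dividing $W$. We obtain a coset of $qW\Lambda_a$. Let $e_1,\dots,e_n$ be a reduced basis of $\Lambda_a$. By \eqref{sol} and \eqref{W}, the coset contains a box
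$$
y=y_1+qW\sum x_ie_i,\qquad|x_i|\leq R,\qquad R\asymp D^{1/(2m)},
$$
throughout which $a_\infty y\in\Omega_\infty'$.

Compute the minors of $\mu_y$ in integral bases. After multiplication by a common $S$-unit, the $F_i$ become integer polynomials in $x$ with coefficients $D^{O_m(1)}$. They have no common factor, by (A4) and the choice of the class modulo $W$. Lemma~\ref{sieve} now gives an $x$ for which $y$ is good at every $p\notin S$.

It remains to bound the measure of the classes $a$ that give the same point $[y]$. Normalise Haar measure so that $\prod_pO_{K,p}^\times$ has volume one, with the usual measure at infinity. Suppose that $a$ and $a'$ both serve for $y$. Then $a_p'/a_p\in O_p^\times$ for $p\notin S$, because good vectors are non-zero modulo every maximal ideal. At $v\in S$ the ratio lies in a fixed compact set. So the measure in question is
$$
\ll\prod_p\,[O_{K,p}^\times:O_p^\times]^{-1}\leq[O_K:O]^{-1}\prod_{p\mid[O_K:O]}\Big(1-\frac1p\Big)^{-m}\ll\frac{D^{1/2}}{[O_K:O]}.
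$$
The measure of $\cG$ is comparable to the class number of $K$ times its regulator. By the Brauer--Siegel theorem in fixed degree, this is $\gg|\disc O_K|^{1/2}D^{-1/2}$. By \eqref{twist}, the number of solutions is therefore $\gg|\disc O|^{1/2}D^{-1}\gg D^{m-2}$.

(ii) Given $\chi$, define
$$
\eta:\Lambda_a\otimes\Z_S\longrightarrow L|_Z,\qquad\alpha y\mapsto\Trd(\alpha f\chi)|_Z\quad(\alpha\in\cA).
$$
This is well defined, since $\alpha\in I$ implies $\alpha\chi\in\cA$. The trace form on $\cA\otimes K$ is non-degenerate, so $\eta$ determines $f\chi|_Z$. It thus determines $\chi$ up to an element of $H^0(\cA)$ that is integral over $\Z_S$ and bounded at $S$. There are $O(1)$ such elements.

Fix a non-zero differential $\omega$ on $C$. We take it to be regular if $g\geq2$, and to be $\mathrm{d}t$ if $C=\PP^1$. The map $\eta$ is determined by the $\Q$-linear functional
$$
\widetilde\eta(y'):=\sum_{\zeta\in Z(\Qb)}\operatorname{Res}_\zeta\frac{\eta(y')\,\omega}{f}.
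$$
This functional has norm $O(1)$ at every place of $S$, because $f\chi$ and $f$ both have size $O(D)$ at infinity and $f/D\in\Omega_\infty$.

If $\omega$ is regular, then a fixed multiple of $\widetilde\eta$ lies in the dual lattice $\Lambda_a^*$. If $\omega=\mathrm{d}t$, which has a double pole, then that multiple lies in a lattice independent of $\chi$ which contains $\Lambda_a^*$ with index $O(D^{2r})$, by \eqref{twist}. By \eqref{sol}, the non-zero vectors of $\Lambda_a^*$ have length $\gg D^{1/m}$. So each coset of $\Lambda_a^*$ contains at most one of our functionals.
\end{proof}

\section{Parametrisation of the surface}
\label{s4}
Let $X$ and $U$ be as in Theorem~\ref{t1}, and fix $x_1\in X(\Q)\cap U$. The surface $X$ is unirational \cite[\S\S29--30]{Man}, so we may choose a general point $x_0\in X(\Q)$. Let $Y$ be the blow-up of $X$ at $x_0$. It is a smooth cubic surface, and the exceptional curve $E$ is a line.

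Write $Q_t$, $t\in\PP^1$, for the pencil of quadrics containing $X$. There is a conic bundle $Y\to\PP^1$ whose fibre over $t$ parametrises the lines in $Q_t$ through $x_0$. If $F$ is the class of a fibre, then $-K_Y=F+E$. Hence
\begin{equation}
\label{class}
-K_X\text{ pulls back to }F+2E.
\end{equation}

The fibres are defined by the ternary form that $Q_t$ induces on
$$
\mathcal{V}:=x_0^\perp/x_0\cong\cO e_1\oplus\cO e_2\oplus\cO(-1).
$$
This form has values in $\cO(1)$, and its discriminant $P$ is a squarefree binary quintic. The vectors $e_1,e_2$ span the tangent plane of $X$ at $x_0$, and they cut out $E$. The even Clifford algebra is
$$
\cA:=\Cl_0(\mathcal{V})=\cO\oplus\cO(-1)\jmath\oplus\cO(-2)^2,\qquad\jmath:=e_1e_2-e_2e_1.
$$
It is a quaternion Azumaya algebra outside $P=0$, and we write $\psi\mapsto\bar\psi$ for its conjugation. The binary quadratic form $b:=\jmath^2$ is squarefree, and $\cO\oplus\cO(-1)\jmath$ is the algebra of the double cover $E\to\PP^1$.

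Since $x_0$ is general, two further conditions hold. First, $b$ is coprime to $P$. Indeed, when the pencil is diagonalised this says that no coordinate of $x_0$ vanishes. Second, $x_1$ corresponds to a point $w_1\in Y(\Q)\setminus E$ on a smooth fibre. We choose coordinates on $\PP^1$ with $P(\infty)\neq0$.

Let $w=(t,v)$ be a point of $Y$ with values in a field, or in $\Z_p$ for a prime $p$ of good reduction. Then $\Cl_1\cdot v$ is a left ideal of $\cA|_t$ and a direct summand of rank two. It maps isomorphically onto $\mathcal{V}\wedge v$ modulo scalars. Let $I_w\subset\cA$ be its inverse image. On a smooth fibre, every left ideal of dimension two arises from exactly one $w$.

The space $H^0(\cA(1))$ is spanned by $\jmath$ and the linear forms. Moreover $e_1\wedge e_2\in\mathcal{V}\wedge v$ if and only if $w\in E$. Over a field we therefore have
\begin{equation}
\label{h0}
h^0(I_w(1))=\begin{cases}1&\text{if }w\notin E,\\2&\text{if }w\in E.\end{cases}
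\end{equation}

We apply \S\ref{s2} with $r=2$, $m=2k-1$, $L=\cO(m)$ and $N_1=\cO(k)$, where $k$ is large. Since $h^0(\cA(k))=2m+1$, the maximal minors of $\mu_y$ are the coordinates of a vector $\psi\in H^0(\cA(k))$ with $\psi y=0$. Thus
\begin{equation}
\label{ell}
\Nrd\psi=f\ell
\end{equation}
for a linear form $\ell$. We take the $F_i$ to be the coefficients of $\Nrd\psi$. The next two lemmas verify (A4).

\begin{lem}
\label{codim}
Let $f$ be squarefree and coprime to $P$. Over $\Qb$, the set of $y$ with $\Nrd\psi=0$ has codimension at least two.
\end{lem}
\begin{proof}
Write $y=(y_1,\dots,y_m)$, with one component $y_i\in\Qb^2$ for each zero $t_i$ of $f$. We may assume that every $y_i\neq0$, and work in $(\PP^1)^m$. If $\Nrd\psi=0$, then either $\ker\mu_y$ contains a non-zero element of norm zero, or it contains none and has dimension at least two.

For $k'\geq1$, the space $H^0(\cA(k'))$ has dimension $4k'-1$. Its subspace $H^0(\cO_E(k'))$ has dimension $2k'+1$ and contains no non-zero element of norm zero, because $E$ is integral. So the elements of norm zero form a projective variety of dimension at most $2k'-3$. There are none for $k'=0$.

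In the first case, suppose that the element vanishes at exactly $s$ of the $t_i$. Dividing by $s$ linear forms gives an element of norm zero in $H^0(\cA(k-s))$, which determines the other $m-s$ points $[y_i]$. These $y$ form a set of dimension at most $2(k-s)-3+s\leq m-2$.

In the second case, fix a linear form $\ell_*$ whose zero $t_*$ satisfies $(fPb)(t_*)\neq0$. A quadratic form in two variables has a non-trivial zero, so $\ker\mu_y$ contains an element $\xi$ with $\Nrd\xi=f\ell_*$. Let $\xi'\in\ker\mu_y$ be independent of $\xi$. The product $\xi'\bar\xi$ vanishes at every $t_i$, so
$$
\xi'\bar\xi=f(\alpha+\beta\jmath)
$$
for a linear form $\alpha$ and a constant $\beta$. This gives $(\alpha+\beta\jmath)\xi=\ell_*\xi'$. As $\Nrd\xi$ has only simple zeros, $\xi$ vanishes nowhere. If $\beta=0$ then $\alpha$ would be a multiple of $\ell_*$, contrary to the independence of $\xi'$. Hence $\beta\neq0$, and $\xi$ belongs to one of the two spaces
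$$
\Xi_\pm:=\big\{\xi\in H^0(\cA(k)):\big(\jmath\pm\sqrt b\,\big)\xi=0\text{ at }t_*\big\}.
$$

Each $\Xi_\pm$ has dimension $2m-1$ and meets $H^0(\cO_E(k))$ in dimension $2k=m+1$. The locus $\Nrd\xi=0$ in $\PP(\Xi_\pm)$ therefore has dimension at most $m-3$. It is cut out by one equation in the locus $\Nrd\xi\in\Qb f\ell_*$, which thus has dimension at most $m-2$. Since $\xi$ determines every $[y_i]$, the proof is complete.
\end{proof}

We assume that $S$ is so large that, modulo each $p\notin S$, the form $bP$ is squarefree and $f_0$ is coprime to $P$.

\begin{lem}
\label{modp}
Let $p\notin S$, and suppose that one of the following holds modulo $p$.
\begin{enumerate}[\upshape (a)]
\item The form $f$ is coprime to $P$. It has at most one multiple zero, and such a zero is double and is not a zero of $b$.
\item The form $f$ is squarefree, and $b$ is a square in the residue field of each common zero of $f$ and $P$.
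\end{enumerate}
Then there is a module $\cF_p$ as in {\rm(A3)} for which $\Nrd\psi$ does not vanish identically on $\cF_p\otimes\overline{\F}_p$.
\end{lem}
\begin{proof}
At a common zero of $f$ and $P$, the form $b$ has a square root in the corresponding local factor of $O_p$. Then $e=\frac12(1+\jmath/\sqrt b)$ is an idempotent of trace one, and we take $\cA e$ as the local factor of $\cF_p$. At the other zeros $\cA$ is Azumaya and we take the standard module.

Now work over $\overline{\F}_p$. Write $f=f_1f_2$, where $f_1$ is linear and its zero $t_1$ is not a zero of $f_2P$. Since $E\cong\PP^1$, there is a section $\gamma\in H^0(\cO_E(k-1))$ with $\Nrd\gamma=f_2$ that vanishes at just one prescribed point of $E$ above each zero of $f_2$.

At a zero outside $P=0$, the element $\gamma$ has rank one by our hypotheses. So $\cA/\cA\gamma$ is the standard module there. At a zero of $P$, we prescribe the point so that $\gamma$ is a unit times $1-e+\varpi e$, where $\varpi$ is a uniformiser. Then $\cA/\cA\gamma$ is $\cA e/\varpi\cA e$ there. Thus $\cA/\cA\gamma$ is the part of $\cF_p\otimes\overline{\F}_p$ supported on $f_2=0$.

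Let $y$ be the class of $1$ on this part. At $t_1$, choose its component $y_1$ so that $\gamma y_1$ is not an eigenvector of $\jmath$. Then
$$
\ker\mu_y=\{\alpha\gamma:\alpha\in H^0(\cA(1)),\ \alpha\gamma y_1=0\}
$$
is spanned by $f_1\gamma$. So $\psi$ is a non-zero multiple of $f_1\gamma$, and $\Nrd\psi\neq0$.
\end{proof}

We next choose the base pair. Let $\ell_1$ be a linear form vanishing at the image of $w_1$, and let $\bar\psi_0$ be a general element of $H^0(I_{w_1}(k))$. For large $k$ these sections generate the first-order jets at every point. Hence $f_0:=\Nrd\psi_0/\ell_1$ is squarefree, coprime to $P\ell_1$ and non-zero at $\infty$. The element $\psi_0$ has rank one at each point of $Z_0$, so it splits $\cA|_{Z_0}$. Let $y_0$ span its kernel. We enlarge $S$ to contain the places at which $U$ imposes a condition.

\begin{lem}
\label{point}
Suppose that the $\Omega_v$ and $\Omega_v'$ are small enough. Then each solution for an admissible $f$ determines a point $w\in Y(\Q)\setminus E$ such that
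\begin{equation}
\label{ideal}
I=I_w\,\psi/\ell
\end{equation}
over $\Z_S$. Its image $x\in X(\Q)$ lies in $U$, and $H(x)\asymp D^{2m+2\kappa+1}$.
\end{lem}
\begin{proof}
We first work over a field of characteristic zero. Suppose that $\psi y=0$ and that \eqref{ell} holds, with $f\ell$ squarefree and coprime to $P$. Locally, $I=\cA\psi$ at the zeros of $f$ and $I=\cA$ elsewhere. So $I\bar\psi/f$ is equal to $\cA\bar\psi$ at the zero of $\ell$, and to $\cA$ elsewhere. It is therefore $I_w$ for a unique point $w$ above the zero of $\ell$. This gives \eqref{ideal} over the field, and an isomorphism $I(k)\cong I_w(1)$.

For the base pair and $\psi_0$ we recover $w_1$. By \eqref{h0}, the kernel of $\mu_{y_0}$ is then spanned by $\psi_0$, so the minors do not all vanish at the base pair. Consequently $\psi$, $\ell$ and $w$ vary continuously near it. For a solution, it follows that $w$ is close to $w_1$ at each $v\in S$, and hence that $x\in U$.

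Compute $\psi$ in integral bases, taking the target of $\mu_y$ to be $\Lambda_a\otimes\cO(k)$. Then $\psi$ and $\ell$ have norm $\asymp1$ at the finite places of $S$. At infinity, \eqref{sol} and \eqref{twist} give
\begin{equation}
\label{size}
\|\psi\|\asymp\covol(\Lambda_a\otimes\cO(k))^{-1}\asymp D^{\kappa+m+1},\qquad\|\ell\|\asymp\frac{\|\psi\|^2}{D}.
\end{equation}

Now let $p\notin S$. As $y$ is good, $\Nrd\psi$, $f$ and $\ell$ are all non-zero modulo $p$. The two sides of \eqref{ideal} are vector bundles on the regular surface $\PP^1_{\Z_p}$. They agree on the generic fibre and at the generic point of the special fibre, so they are equal. Modulo $p$ we deduce that
$$
h^0(I_w(1))=h^0(I(k))=\dim\ker\mu_y=1.
$$
By \eqref{h0}, the reduction of $w$ does not lie on $E$.

Thus $w$ avoids $E$ modulo all $p\notin S$, and it stays in a compact subset of $(Y\setminus E)(\Q_v)$ for $v\in S$. The height of $w$ relative to $E$ is therefore $\asymp1$. By \eqref{class} we have $H(x)\asymp\|\ell\|$, and \eqref{size} completes the proof.
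\end{proof}

\section{The proof of Theorem~\ref{t1}}
\label{s5}
We must produce many admissible forms, and then bound the number of solutions that lead to the same point.

Fix a large prime $p_1\notin S$. By the prime polynomial theorem in arithmetic progressions, there is a form $h_1$ of degree $m-5$ such that $f_0+Ph_1$ is irreducible modulo $p_1$. Let $q$ be a large power of the product of the primes in $S$, and let $\tau>0$ be a small constant. By the Chebotarev density theorem, for all large $D$ there is a prime
$$
u\in[D,(1+\tau)D],\qquad u\equiv1\pmod{qp_1},
$$
which splits completely in the field generated by the zeros $\theta$ of $P$ and the numbers $\sqrt{b(\theta)}$. We consider the forms
$$
f=uf_0+Ph,
$$
where $h$ is an integral form of degree $m-5$ with $\|h\|\leq\tau D$, $h\equiv0\pmod q$ and $h\equiv h_1\pmod{p_1}$. These forms are irreducible and satisfy the conditions in (A1) at the places of $S$. They are coprime to $P$ modulo every prime $p\notin S$ other than $u$.

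The forms that violate the condition on multiple zeros in Lemma~\ref{modp}(a) make up a closed subscheme. Its intersection with our affine space of forms $h$ has codimension at least two over $\Q$, since the jets of $f$ away from $P=0$ can be prescribed freely. It is a proper subset modulo every $p\notin S$.

Fix a class for $h$ modulo $W$ that avoids this subscheme and is compatible with the condition at $p_1$. We are left with a box containing $\gg(D/W)^{m-4}\gg D^{m-5}$ forms. By Lemma~\ref{sieve}, all but a proportion $o(1)$ of them satisfy Lemma~\ref{modp}(a) at every $p\notin S\cup\{u\}$. Modulo $u$ we have $f\equiv Ph$. The discriminant of $Ph$ is a non-zero polynomial in $h$ modulo $u$, so almost all the forms satisfy Lemma~\ref{modp}(b) at $u$. Almost all satisfy (A2) as well, by Lemma~\ref{roots}.

Lemmas~\ref{codim} and~\ref{modp} now show that there are $\gg D^{m-5}$ admissible forms. By Proposition~\ref{prop}(i), they have $\gg D^{2m-7}$ solutions in total.

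Suppose that two solutions give the same point $x$, and hence the same $w$. Denote their data by $f,I,\psi,\ell$ and $f',I',\psi',\ell'$. The ratio $\ell/\ell'$ is an $S$-unit. Put $\chi:=(\ell/\ell')\psi^{-1}\psi'$. By \eqref{ideal} and \eqref{ell},
$$
I\chi=I'\subset\cA,\qquad f\chi=\bar\psi\psi'/\ell'.
$$
By \eqref{size}, $f\chi$ has norm $O(D)$ at infinity, and it has norm $O(1)$ at the other places of $S$. Proposition~\ref{prop}(ii) shows that, once the first solution is given, there are $O(D^4)$ choices for $\chi$ and hence for the second solution.

By Lemma~\ref{point} there is therefore a constant $A$ such that
$$
N\big(U,AD^{2m+2\kappa+1}\big)\gg D^{2m-11}
$$
for all large $D$. Since $\kappa$ does not depend on $m$, we may choose $m$ so that $(2m-11)/(2m+2\kappa+1)>1-\epsilon$. This proves Theorem~\ref{t1}.

\section{The proofs of Theorems~\ref{t2} and~\ref{t3}}
\label{s6}
Let $C$ and $\cA$ be as in Theorem~\ref{t3}, and write $M=M(\cA)$. Take a line bundle $N$ of large degree, and put $L=N^{\otimes r}$. For a general $\chi_0\in H^0(\cA\otimes N)$, the section $f_0:=\Nrd\chi_0$ has a reduced divisor. We let $y_0$ span the kernel of $\chi_0$ along it. If $I$ is the annihilator of a generator $y$ and is stable, then $I\otimes N$ is a point of $M$. The base pair gives the point $[\cA]$.

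Take $N_1$ so positive that the maximal minors of $\mu_y$ are the Pl\"ucker coordinates of $I$ in a projective embedding of the scheme of left ideals of colength $rm$. Let the $F_i$ define the closed subscheme of ideals that are not stable. After enlarging $S$, a vector $y\in\cF_p$ is good precisely when it generates $\cF_p$ and $I$ is stable modulo $p$.

\begin{lem}
\label{stable}
If $m$ is large then, for every effective divisor $Z$ of degree $m$ on $C_{\Qb}$, the common zeros of the $F_i$ in $E_0|_Z$ have codimension at least two.
\end{lem}
\begin{proof}
The vectors $y$ that fail to generate have codimension $r\geq2$. For the others we have $I=E_0\otimes G_y$, where $G:=E_0^*$ and $G_y$ is the kernel of the surjection $y:G\to\cO_Z$. The degree of $G_y$ is $\deg G-m$, which is prime to $r$. If $G_y$ is not stable, it therefore has a subbundle $G'$ of some rank $0<j<r$ with
$$
r\deg G'-j\deg G_y\geq1.
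$$
Let $G''$ be the saturation of $G'$ in $G$, and put $s=\deg G''-\deg G'$. Then $G''/G'$ is an ideal of $\cO_Z$ of length $s$. So $y$ kills $G''$ along one of finitely many subschemes of $Z$ of length $m-s$. For given $G''$, this imposes $j(m-s)$ independent linear conditions on $y$.

By Popa and Roth~\cite{PR}, there is a constant $d_0$, depending only on $G$, such that the subbundles $G''$ of rank $j$ and of a given degree below $d_0$ form a family of dimension
$$
j\deg G-r\deg G''-j(r-j)(g-1).
$$
The vectors $y$ arising from such subbundles have codimension at least
$$
(r\deg G'-j\deg G_y)+(r-j)s+j(r-j)(g-1)\geq2.
$$
The subbundles of degree at least $d_0$ form a bounded family that does not depend on $m$. For these we have $s\leq jm/r+O(1)$, so the number $j(m-s)$ of conditions tends to infinity with $m$.
\end{proof}

By constructibility, the lemma remains true in characteristic $p$ for all $p$ outside a finite set, which we add to $S$. Then (A3) and (A4) hold for every $f$ that satisfies (A1).

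For large $m$, the class $L$ contains a closed point of degree $m$ modulo a fixed prime $p_1\notin S$, by Weil's bounds for the $L$-functions of the curve. We prescribe this reduction for $f$, together with the conditions at $S$ and a primitive class modulo $W$. Since $h^0(L)=m+1-g$, Lemmas~\ref{sieve} and~\ref{roots} give $\gg D^{m-g}$ admissible sections. If $S$ is large and the neighbourhoods are small, each solution gives a point $x\in M(\Q)\cap U$.

\begin{lem}
\label{height}
The anticanonical height of $x$ is $\asymp D^{2m+2\kappa+r(2g-2)}$.
\end{lem}
\begin{proof}
The tangent space of $M$ at $x$ is $H^1$ of the trace-free part of $\End_\cA(I)$. Up to a constant factor, the canonical bundle of $M$ is therefore the determinant of the cohomology of $\End_\cA(I)$. As $I$ is stable modulo all $p\notin S$, it gives the correct integral structure at those primes.

Write $\Lambda=\cA/I$, and let $\Lambda^\vee$ be its dual over $\cO_Z$. There are exact sequences of sheaves
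\begin{gather*}
0\to\End_\cA(I)\to\Hom_\cA(I,\cA)\to\Hom_\cA(I,\Lambda)\to0,\\
0\to\cA\to\Hom_\cA(I,\cA)\to\Ext^1_\cA(\Lambda,\cA)\to0,\\
0\to\cO_Z\to\Lambda\to\Hom_\cA(I,\Lambda)\to\Ext^1_\cA(\Lambda,\Lambda)\to0.
\end{gather*}
The two $\Ext$ sheaves are $\Lambda^\vee(Z)$ and $\cO_Z(Z)$ respectively.

These sequences exist in families. So the resulting isomorphism of determinants has norm $\asymp1$ at each $v\in S$, provided that at infinity we normalise $\cO(Z)$ by the section $f/D\in\Omega_\infty$. Hence the height of $x$ is
$$
\asymp\frac{\covol(\Lambda^\vee(Z))}{\covol(\Lambda)}\cdot\frac{\covol(\cO_Z)}{\covol(\cO_Z(Z))}.
$$
With this normalisation, $\cO_Z(Z)$ is the lattice $L|_Z$ scaled by $D^{-1}$. By \eqref{twist}, the second ratio is $\asymp D^m\cdot D^m$. The residue pairing identifies $\Lambda^\vee(Z)\otimes K_C$ with the dual lattice of $\Lambda$. So \eqref{sol} and \eqref{twist} show that the first ratio is $\asymp D^{2\kappa+r(2g-2)}$.
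\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Suppose that two solutions, with data $f,I$ and $f',I'$, give the same point $x$. By stability, the $\cA$-linear maps from $I$ to $I'$ form a one-dimensional space over $\Q$. A non-zero one is right multiplication by an element $\chi$ with $\Nrd\chi=cf'/f$, where $c\in\Q^\times$.

Scale $\chi$ so that it is primitive at each $p\notin S$ and $\|f\chi\|_v\asymp1$ at the finite places of $S$. A non-zero map between stable bundles of the same slope is an isomorphism. Applying this modulo $p$ shows that $I\chi=I'$ over $\Z_S$, and that $c$ is an $S$-unit. Applying it over $\Q_v$, and using the compactness of $\Omega_v\times\Omega_v'$, gives
$$
|c|_v\asymp\|f\chi\|_v^r\quad(v\in S,\ v\neq\infty),\qquad|c|_\infty\asymp\|f\chi/D\|_\infty^r.
$$
The product formula now yields $\|f\chi\|_\infty\asymp D$. By Proposition~\ref{prop}(ii), each point $x$ arises from $O(D^{2r})$ solutions.

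Proposition~\ref{prop}(i) and Lemma~\ref{height} therefore give $\gg D^{2m-g-2-2r}$ points of $U$ of height $O(D^{2m+2\kappa+r(2g-2)})$. The theorem follows on taking $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $C$ be the curve of genus two that parametrises the rulings of the quadrics containing $X$. The even Clifford algebra of the pencil is an Azumaya algebra $\mathcal{B}$ of degree four on $C$; see \cite{Kuz}. The spinor modules $\mathcal{S}_x=\Cl_1\cdot x$, for $x\in X$, form a family of $\mathcal{B}$-modules defined over $\Q$.

Over $\Qb$ the algebra $\mathcal{B}$ splits, and the $\mathcal{S}_x$ correspond to bundles of rank two. This is the universal family that identifies $X_{\Qb}$ with the moduli space of stable bundles of rank two with a fixed determinant of odd degree; see \cite{NR,DR} and, for the description by spinor bundles, \cite{BO,FK}.

Take $x_0\in X(\Q)\cap U$ and put $\cA=\End_{\mathcal{B}}(\mathcal{S}_{x_0})$. The map $x\mapsto\Hom_{\mathcal{B}}(\mathcal{S}_x,\mathcal{S}_{x_0})$ is a morphism $X\to M(\cA)$ over $\Q$, and it sends $x_0$ to $[\cA]$. It is an isomorphism over $\Qb$, and hence over $\Q$. Since $-K_X=\cO(2)$, the anticanonical height is comparable to $H^2$. Theorem~\ref{t3} now gives the result.
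\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} V. V. Batyrev and Yu. I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'ee des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990), 27--43.

\bibitem{BO} A. Bondal and D. Orlov, \emph{Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.

\bibitem{BB} R. de la Bret\`eche and T. D. Browning, \emph{Manin's conjecture for quartic del Pezzo surfaces with a conic fibration}, Duke Math. J. 160 (2011), 1--69.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{The geometric sieve for quadrics}, Forum Math. 33 (2021), 147--165.

\bibitem{BS} T. D. Browning and E. Sofos, \emph{Counting rational points on quartic del Pezzo surfaces with a rational conic}, Math. Ann. 373 (2019), 977--1016.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Approximation faible pour les intersections de deux quadriques en dimension 3}, C. R. Acad. Sci. Paris 314 (1992), 127--132.

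\bibitem{DR} U. V. Desale and S. Ramanan, \emph{Classification of vector bundles of rank 2 on hyperelliptic curves}, Invent. Math. 38 (1976), 161--185.

\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random Walks and Geometry, de Gruyter, 2004, 431--444.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.

\bibitem{FK} A. Fonarev and A. Kuznetsov, \emph{Derived categories of curves as components of Fano manifolds}, J. London Math. Soc. 97 (2018), 24--46.

\bibitem{FLS} C. Frei, D. Loughran and E. Sofos, \emph{Rational points of bounded height on general conic bundle surfaces}, Proc. London Math. Soc. 117 (2018), 407--440.

\bibitem{HS} N. Hoffmann and U. Stuhler, \emph{Moduli schemes of generically simple Azumaya modules}, Doc. Math. 10 (2005), 369--389.

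\bibitem{Kuz} A. Kuznetsov, \emph{Derived categories of quadric fibrations and intersections of quadrics}, Adv. Math. 218 (2008), 1340--1369.

\bibitem{LMV} J. Li, S. L. Rydin Myerson and P. Vishe, \emph{A two-dimensional delta symbol method and its application to pairs of quadratic forms}, arXiv:2411.11355.

\bibitem{Lie} M. Lieblich, \emph{Moduli of twisted sheaves}, Duke Math. J. 138 (2007), 23--118.

\bibitem{Man} Yu. I. Manin, \emph{Cubic Forms}, 2nd ed., North-Holland, 1986.

\bibitem{NR} M. S. Narasimhan and S. Ramanan, \emph{Moduli of vector bundles on a compact Riemann surface}, Ann. of Math. 89 (1969), 14--51.

\bibitem{PR} M. Popa and M. Roth, \emph{Stable maps and Quot schemes}, Invent. Math. 152 (2003), 625--663.

\bibitem{Ray} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982), 103--125.

\bibitem{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. 91 (1988), 505--524.

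\bibitem{SS} P. Salberger and A. N. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991), 517--536.

\bibitem{Ser} J.-P. Serre, \emph{Topics in Galois Theory}, Jones and Bartlett, 1992.

\bibitem{Sof} E. Sofos, \emph{Uniformly counting rational points on conics}, Acta Arith. 166 (2014), 1--14.

\bibitem{Spr} T. A. Springer, \emph{Sur les formes quadratiques d'indice z\'ero}, C. R. Acad. Sci. Paris 234 (1952), 1517--1519.

\bibitem{Tan} S. Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.

\end{thebibliography}

\end{document}
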